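# Liouville and Bernstein theorems for Hermitian structures and harmonic morphisms on Euclidean spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all harmonic morphisms from $\mathbb R^5$ and $\mathbb R^6$ to a Riemann surface, and all Hermitian structures on $\mathbb R^6$, with no growth or energy assumptions. The second classification holds on the complement of any closed set of zero area, and this is sharp. Every complex-valued harmonic morphism on a domain of $\mathbb R^6$ is, near a generic point, holomorphic for a Hermitian structure. This fails on $\mathbb R^{14}$. In all dimensions, Hermitian structures extend holomorphically to the harmonic hull of their domain, and every Hermitian structure on $\mathbb R^{2n}$ is cosymplectic.

## 1. Introduction

A *Hermitian structure* on an open set $\Omega\subset\mathbb R^{2n}$, $n\ge2$, is a smooth integrable almost complex structure $J$ that is orthogonal for the Euclidean metric. This notion is conformally invariant. The structure is *cosymplectic*, or *balanced*, if its divergence $\delta J$ vanishes.

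Write $\langle\ ,\ \rangle$ for the complex bilinear extension of the metric. A map $\phi$ to a Riemann surface is a *harmonic morphism* if, in local coordinates on the surface,
$$\Delta\phi=0,\qquad \langle\nabla\phi,\nabla\phi\rangle=0. \tag{1}$$

Baird and Wood [BW2] constructed harmonic morphisms from Hermitian structures, and found the first global examples that do not arise from Kähler structures. Their basic global structure on $\mathbb R^6$ belongs to the following family. Let $f=\beta/\alpha:\mathbb C\to\mathbb{CP}^1$, where $\alpha,\beta$ are entire with no common zero. The *warped product* $J_f$ is the Hermitian structure on $\mathbb R^6=\mathbb C^3\ni(z,q_1,q_2)$ with global holomorphic coordinates
$$z,\qquad w_1=\alpha(z)q_1-\beta(z)\bar q_2,\qquad w_2=\alpha(z)q_2+\beta(z)\bar q_1. \tag{2}$$

Their work raises three questions. Does every harmonic morphism come from a Hermitian structure? What are all the global Hermitian structures? What are all the global harmonic morphisms?

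### Previous results

* Harmonic morphisms from $\mathbb R^3$ to surfaces were classified in [BW1]. In dimension four, all three questions were answered by Wood [Wo], with critical points treated by Ville [V].
* In higher dimensions, [BW2, BW3] give local representations of harmonic morphisms *assumed* to be holomorphic for a Hermitian structure. Riedler [R] treats homogeneous polynomial harmonic morphisms on $\mathbb R^5$ and $\mathbb R^6$ *assumed* to be holomorphic in some linear variable (an "axis of holomorphy"). He notes that he knows no polynomial example without an axis, in any dimension.
* Salamon and Viaclovsky [SV] classified Hermitian structures on $S^4\setminus K$ for closed $K$ with $\mathcal H^1(K)=0$. Borisov, Salamon and Viaclovsky [BSV] proved that a Hermitian structure on $S^6\setminus K$ is conformally a warped product if $K$ is *finite* and $\int\|\nabla J\|^6<\infty$. On $\mathbb R^{2n}$ they proved that asymptotically constant structures are constant.
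* *Compact* flat Hermitian manifolds are balanced, by a theorem of Gauduchon (see [KYZ]). They were classified by Khan, Yang and Zheng [KYZ] in real dimension six, and by Wang, Yau and Zheng [WYZ] in general.

### New results

Let $D_x=T^{0,1}_x\subset\mathbb C^{2n}$. We call the affine plane $P_x=x+D_x$ a *leaf* of $J$. For $p=c+iy\in\mathbb C^{2n}$ put
$$\sigma(p)=\{x\in\mathbb R^{2n}:\langle p-x,p-x\rangle=0\}=\{x:|x-c|=|y|,\ x-c\perp y\}.$$
This is a $(2n-2)$-sphere, or a point if $p$ is real. Let $\widehat\Omega$ be the open set of $p$ such that $\sigma(p)$ lies in $\Omega$ and is contractible in $\Omega$. **When $n=3$ we drop the contractibility requirement.** The set $\widehat\Omega$ contains the classical harmonic hull of $\Omega$.

**Theorem A.** *Let $J$ be a Hermitian structure on an open set $\Omega\subset\mathbb R^{2n}$. Each point of $\widehat\Omega$ lies on exactly one leaf, and the leaves foliate $\widehat\Omega$ holomorphically. Moreover*
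$$|\delta J|(x)\le \frac{4(n-1)}{\operatorname{dist}(x,\partial\Omega)},$$
*and the constant is sharp. In particular, every complete flat Hermitian manifold is balanced, and its holomorphic functions are harmonic morphisms.*

**Theorem B (Liouville theorem).** *Let $K\subset S^6$ be nonempty and closed, with $\mathcal H^2(K)=0$. Every Hermitian structure on $S^6\setminus K$ becomes the restriction of some $J_f$ after a conformal transformation taking a point of $K$ to $\infty$. In particular, every Hermitian structure on $\mathbb R^6$ is isometric to some $J_f$.*

The hypothesis on $K$ is sharp. Invert a constant structure on $\mathbb R^4$ and take the product with $\mathbb C$. The result has a 2-sphere of non-removable singularities.

**Corollary.** *A compact connected locally conformally flat Hermitian 6-manifold of positive scalar curvature is conformally biholomorphic to a Hopf manifold $(\mathbb C^3\setminus0)/\Gamma$ with $\Gamma\subset\mathbb R_+\times U(3)$.*

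**Theorem C (local theorem).** *Let $\phi$ be a complex-valued harmonic morphism on a domain of $\mathbb R^6$. Near each point of a dense open subset, $\phi$ is holomorphic for some Hermitian structure.*

Thus, near generic points, the construction of [BW2] gives every such map in dimension six. Adding a variable gives the same in dimension five.

**Theorem D (Bernstein theorem).** *Let $\Sigma$ be any Riemann surface. Up to isometries of the domain:*

1. *The harmonic morphisms $\mathbb R^6\to\Sigma$ are exactly the maps $F(z,w_1,w_2)$, with $w_1,w_2$ as in (2) and $F:\mathbb C^3\to\Sigma$ holomorphic.*
2. *The harmonic morphisms $\mathbb R^5=\mathbb C\times\mathbb R^3\to\Sigma$ are exactly the maps $(z,y)\mapsto F(z,\langle\eta(z),y\rangle)$, with $F:\mathbb C^2\to\Sigma$ and $\eta:\mathbb C\to\mathbb C^3\setminus0$ holomorphic and $\langle\eta,\eta\rangle=0$.*

The analogues of Theorems B, C and D all fail in higher dimensions.

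**Theorem E.**

1. *A Hermitian structure on $\mathbb R^8$ either preserves a constant orthogonal splitting $\mathbb R^2\oplus\mathbb R^6$ and is a warped product on each $\mathbb R^6$-slice, or is obtained from a constant structure by reversing its sign along the lines of a holomorphic fibration of $\mathbb C^4$ by complex lines.*
2. *There is a Hermitian structure on $\mathbb R^8$ preserving no nonzero proper constant subspace. There is a polynomial harmonic morphism $\mathbb R^8\to\mathbb C$ with $\mathbb C$-linearly independent partial derivatives, hence with no axis of holomorphy.*
3. *There is a Hermitian structure $J$ on $\mathbb R^{10}$ such that $(\mathbb R^{10},J)$ is not Stein.*
4. *There is a polynomial harmonic morphism $\mathbb R^{14}\to\mathbb C$ that is not holomorphic for any Hermitian structure on any open set, even after adding variables.*

We do not decide the analogue of Theorem C in dimensions 7 to 13, or the existence of an axis in dimension 7.

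## 2. The extension theorem

A *null plane* is an affine $n$-plane in $\mathbb C^{2n}$ whose direction $D$ is isotropic, so that $D=D^\perp$. It contains exactly one real point. The directions form two connected families, and $D,\tilde D$ lie in the same family exactly when $\dim(D\cap\tilde D)\equiv n\pmod 2$.

We recall the local description from [BW2, §2]. Given $x_0\in\Omega$, take unitary coordinates $q$ for the constant structure $J_{x_0}$, centred at $x_0$. Extend $q$ and $\bar q$ to holomorphic coordinates $(q,\zeta)$ on $\mathbb C^{2n}$. The quadratic form is then $q\cdot\zeta=\sum q_j\zeta_j$.

Near $x_0$ we have $D_x=\{dq=M\,d\zeta\}$, with $M$ skew and $M(x_0)=0$. Integrability says that $M$ is $J$-holomorphic, and $w=q-M\bar q$ is then a holomorphic chart. So the leaves are
$$P_w=\{q=w+M(w)\zeta\},\qquad M\text{ holomorphic}. \tag{3}$$
It follows that $J$ is real analytic and that its leaves foliate a complex neighbourhood of $x_0$. The $J$-holomorphic functions are those whose complexifications are constant on the leaves. Conversely, a holomorphic foliation by pieces of null planes near a real point has the form (3), and defines a Hermitian structure.

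By (3), $x\mapsto P_x$ is a holomorphic immersion of $(\Omega,J)$ into the Grassmannian of $n$-planes in $\mathbb{CP}^{2n}$. Hence $(\Omega,J)$ carries a Kähler form $\kappa$. This is the observation behind LeBrun's proof that $S^6$ has no Hermitian structure [L].

### Proof of Theorem A

The set $E=\{(x,p):p\in P_x\}$ is a complex manifold with charts $(w,\zeta)$. The projection $\Phi:E\to\mathbb C^{2n}$ is holomorphic. Since $D_x=\{iy-J_xy:y\in\mathbb R^{2n}\}$, we may identify $E$ with $\Omega\times\mathbb R^{2n}$, and then
$$\Phi(x,y)=x-J_xy+iy .$$
The real Jacobian is $1$ along $y=0$. So the complex orientation of $E$ agrees with the orientation of $\Omega\times\mathbb R^{2n}$ as an open subset of $\mathbb C^{2n}$.

Fix $p=c+iy_0\in\widehat\Omega$, and let $U\subset\Omega$ be a tubular neighbourhood of $\sigma(p)$. Then $\kappa$ is exact on $U$, and $J:U\to O(2n)/U(n)$ is homotopic to a constant. This is clear if $\sigma(p)$ is contractible in $\Omega$. For $n=3$ it always holds, because $H^2(S^4)=0$, $SO(6)/U(3)=\mathbb{CP}^3$ and $\pi_4(\mathbb{CP}^3)=0$.

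The fibre $\Phi^{-1}(p)$ is identified with $\{x:p\in P_x\}$. This is a closed analytic subset of $(\Omega,J)$ contained in $\sigma(p)$, so it is compact. A component of dimension $k>0$ would have $\int\kappa^k>0$, contradicting Stokes' theorem. So the fibre is finite.

For any continuous field $J'$ of orthogonal complex structures on $U$, the solutions of $x-J'_xy+iy=p$ lie in the fixed compact set $\sigma(p)\times\{y_0\}$. Therefore the Brouwer degree of $\Phi$ over $p$ does not change as we deform $J|_U$ to a constant. For a constant structure the degree is $1$.

An isolated preimage under a holomorphic map has local degree at least $1$, with equality only if the differential is invertible there. Hence $p$ has exactly one preimage, and $d\Phi$ is invertible at it. So $\Phi:\Phi^{-1}(\widehat\Omega)\to\widehat\Omega$ is biholomorphic. This proves the first assertion.

In the chart (3), the Jacobian determinant of $\Phi$ is
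$$j(w,\zeta)=\det(I+A_\zeta),\qquad A_\zeta u=(\partial_uM)\zeta . \tag{4}$$
Put $w=0$ and $d=\operatorname{dist}(x_0,\partial\Omega)$. For $p=(0,\zeta)$ we have
$$\sigma(p)=\{|q|^2=q\cdot\zeta\}\subset\{|q|\le|\zeta|\}.$$
Hence $j(0,\zeta)\ne0$ for $|\zeta|<d$. Since $A_\zeta$ is linear in $\zeta$, its eigenvalues have modulus at most $|\zeta|/d$. One of them is zero, because $\zeta\cdot A_\zeta u=0$ for all $u$.

Now $\operatorname{tr}A_\zeta=\tau\cdot\zeta$, where $\tau_k=\sum_i\partial_iM_{ik}(0)$. It follows that $|\tau|\le(n-1)/d$. From $w=q-M\bar q$ we get $dw=dq$ and $\Delta w=4\tau$ at $x_0$. Every $J$-holomorphic function satisfies $\Delta\phi=-d\phi(J\delta J)$ [BW2, §3.1]. Thus
$$|\delta J|=4|\tau|\le4(n-1)/d .$$

Equality holds on $\mathbb R^{2n}\setminus0$ for the structure with holomorphic coordinates $q/|q|^2$, since $\Delta(q/|q|^2)=-4(n-1)q/|q|^4$. The last assertion follows by taking $d=\infty$ on the universal cover. ∎

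## 3. Null planes in dimension six

For $n=3$ write $M\zeta=m\times\zeta$ with $m\in\mathbb C^3$. Put
$$P(w,m)=\{q=w+m\times\zeta\}.$$
Its direction is $\{(m\times e,e):e\in\mathbb C^3\}$. For a family (3), let $N=dm$ be the Jacobian matrix of $m(w)$, so that $A_\zeta u=Nu\times\zeta$.

**Lemma 1.**

(a) *If $m\neq\tilde m$, then $P(w,m)$ and $P(\tilde w,\tilde m)$ meet exactly when $(m-\tilde m)\cdot(w-\tilde w)=0$. They then meet in a line.*

(b) *We have $j=1+\zeta\cdot\operatorname{curl}m+\zeta\cdot\operatorname{adj}(N)\zeta$. If $j(w,\cdot)$ has degree at most one, then $\operatorname{rank}N(w)\le1$.*

*Suppose now that $N$ has constant rank one. Write locally $m=m(s(w))$, with $s$ a submersion to $\mathbb C$ and $m'\ne0$.*

(c) *If $j\equiv1$, the level sets of $s$ are open pieces of affine planes $\Lambda_s=\{m'(s)\cdot w=\mathrm{const}\}$.*

(d) *If the curve $m(s)$ lies in a line with direction $e$, then $a=(m\times e,e)$ is a constant vector tangent to all the leaves, and $2\langle a,\cdot\rangle=e\cdot w$ on $P_w$. Otherwise, for $(s,t)$ in a dense open set, $m(s)-m(t)$ is parallel to neither $m'(s)$ nor $m'(t)$.*

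*Proof.* (a) The map $\zeta\mapsto(m-\tilde m)\times\zeta$ has rank two and image $(m-\tilde m)^\perp$.

(b) We have $\det A_\zeta=0$, $\operatorname{tr}A_\zeta=\zeta\cdot\operatorname{curl}m$ and $\operatorname{adj}A_\zeta=\operatorname{adj}(N)\zeta\zeta^T$. This gives the formula. If the quadratic term vanishes, $\operatorname{adj}N$ is skew and so has even rank. A $3\times3$ adjugate has rank $0$, $1$ or $3$. Hence $\operatorname{adj}N=0$.

(c) Here $0=\operatorname{curl}m=\nabla s\times m'(s)$. So the normal direction of each level set is constant.

(d) The first statement is a direct computation. For the second, suppose $(m(s)-m(t))\times m'(s)\equiv0$. Then $m(s)-m(t)$ has constant direction for fixed $t$, so the curve lies in a line. The same holds with $s$ and $t$ exchanged. ∎

## 4. The Liouville theorem

Send a point of $K$ to $\infty$. From now on $K$ denotes the part of the set in $\mathbb R^6$, and $\Omega=\mathbb R^6\setminus K$. Since $\mathcal H^2(K)=0$, the complement of $K$ in any affine subspace of dimension at least three is connected and dense.

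Let $C_b=\{p\in\mathbb C^6:\langle p-b,p-b\rangle=0\}$. By Theorem A, **a point on two distinct leaves lies on $C_b$ for some $b\in K$.**

**Lemma 2.** *Let $T$ be a connected complex manifold and $\gamma:T\to\mathbb C^6$ a holomorphic map with image in $\bigcup_{b\in K}C_b$. Then the image lies in a single $C_b$, $b\in K$.*

*Proof.* By the identity theorem we may take $T$ to be a polydisc. Put $G(b,t)=\langle\gamma(t)-b,\gamma(t)-b\rangle$, and suppose $G(b,\cdot)\not\equiv0$ for every $b\in K$.

At each zero of $G$ in $K\times T$, some derivative $\partial_t^\nu G$ vanishes while some $\partial_{t_i}\partial_t^\nu G$ does not. By the implicit function theorem, the zeros are covered by countably many smooth graphs $t_i=g(b,(t_l)_{l\ne i})$. For fixed $(t_l)_{l\neq i}$, the image of $K$ under such a $g$ has zero area. By Fubini's theorem, the zeros project to a null set in $T$. But by hypothesis they project onto $T$. ∎

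### Proof of Theorem B

**Step 1. The point at infinity can be chosen so that $x\mapsto D_x$ has complex rank at most one.**

Suppose the rank is at least two on a chart $W$ as in (3). In $W\times W$, the set $\{m(w)=m(\tilde w)\}$ has dimension at most four. The zero set of $(m(w)-m(\tilde w))\cdot(w-\tilde w)$ is nonempty and has dimension at least five. So it contains a connected 5-dimensional submanifold $Z$ on which $m(w)\ne m(\tilde w)$.

By Lemma 1(a), the intersections $P_w\cap P_{\tilde w}$ form a holomorphic family of lines over $Z$. By Lemma 2, applied to the total space of this family, they all lie in one cone $C_b$. Move the origin to $b$.

For $x\in\Omega$, the set
$$P_x\cap C_0=\{x+v:v\in D_x,\ 2\langle x,v\rangle=-|x|^2\}$$
is an affine 2-plane not containing $0$. For these $v$ we have $x+v=R_xv$, where $R_x$ is the reflection in $x^\perp$. So $P_x\cap C_0$ spans $D_x^*:=R_xD_x$. This is the $(0,1)$-space, at $x/|x|^2$, of the structure obtained from $J$ by inversion. In particular $D^*$ is $J$-holomorphic.

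For $(w,\tilde w)\in Z$, the spaces $D^*_w$ and $D^*_{\tilde w}$ share a 2-dimensional subspace and lie in the same family. Hence they are equal. So the linear map $(u,\tilde u)\mapsto dD^*(u)-dD^*(\tilde u)$ vanishes on the hyperplane $T_{(w,\tilde w)}Z$, and $dD^*$ has rank at most one at both $w$ and $\tilde w$.

Thus $Z\subset W_1\times W_1$, where $W_1\subset W$ is the analytic set on which $\operatorname{rank}dD^*\le1$. Since $\dim Z=5$, we get $\dim W_1=3$. So $dD^*$ has rank at most one on all of $\Omega$. Take $b$ as the new point at infinity.

If the rank is identically zero, $J$ is constant and we are done. Otherwise let $\Omega'$ be the open set where the rank is one.

**Step 2. Leaves through distinct points of $\Omega'$ are disjoint.**

Suppose two of them meet. Their directions $D,\tilde D$ are distinct and in the same family, so they intersect in a line. Choose linear coordinates $(z,\tilde z,u,\tilde u)\in\mathbb C\times\mathbb C\times\mathbb C^2\times\mathbb C^2$ in which the quadratic form is $z\tilde z+u\cdot\tilde u$ and
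$$D=\{z=0,\ u=0\},\qquad \tilde D=\{z=0,\ \tilde u=0\}.$$
Since the rank is one, the nearby leaves with direction $D$ form a surface $S$ in $(z,u)$-space. Those with direction $\tilde D$ form a surface $\tilde S$ in $(z,\tilde u)$-space. The analytic set
$$\{(z,u,\tilde u):(z,u)\in S,\ (z,\tilde u)\in\tilde S\}$$
is nonempty and has dimension at least three at every point. Let $T$ be a nonempty connected open subset of its regular locus.

Every point of $T\times\mathbb C_{\tilde z}$ lies on two leaves. By Lemma 2 this set lies in one cone $C_b$. Moving the origin to $b$, we get $z=0$ and $u\cdot\tilde u=0$ on $T$.

So $T$ is open in $(S\cap\{z=0\})\times(\tilde S\cap\{z=0\})$. It therefore contains a product of two local analytic subsets of $\mathbb C^2$ whose dimensions sum to at least three. But their linear spans annihilate each other, which is impossible.

**Step 3. Conclusion.**

Take a chart (3) inside $\Omega'$. By Step 2, $\Phi$ is injective on $W\times\mathbb C^3$. So its Jacobian $j$ has no zeros. As $j$ is polynomial in $\zeta$, we have $j\equiv1$, and Lemma 1(c) applies.

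The real points of the planes $P(w,m(s))$, for $w$ in the whole plane $\Lambda_s$, form a real affine 4-plane $F_s$. The structure $J$ is constant on an open piece of $F_s$, hence on the connected set $F_s\setminus K$. Also $dJ\ne0$ somewhere on $F_s\setminus K$, so $F_s\cap\Omega'$ is open and dense in $F_s$ by analyticity. Thus, for $w$ in a dense open subset of $\Lambda_s$, the plane $P(w,m(s))$ is the leaf of a point of $\Omega'$.

Suppose the curve $m(s)$ does not lie in a line. By Lemma 1(d), there are $s,t$ such that $w\mapsto(m(s)-m(t))\cdot w$ is nonconstant on both $\Lambda_s$ and $\Lambda_t$. It maps each of the two dense open subsets onto a dense open subset of $\mathbb C$, so it takes a common value on them. By Lemma 1(a), this contradicts Step 2.

So the curve lies in a line. By Lemma 1(c) and (d), there is a constant vector $a\neq0$ such that, locally, $a\in D_x$ and $J$ depends only on $z=\langle a,x\rangle$. By analyticity, $a\in D_x$ on all of $\Omega$, and $J$ is constant on each of the nonempty connected sets $\{z=c\}\setminus K$.

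Hence $J$ is constant on the plane spanned by $\operatorname{Re}a$ and $\operatorname{Im}a$. On the orthogonal $\mathbb R^4$ it is given by a map $f(z)$ from $\mathbb C$ to $SO(4)/U(2)=\mathbb{CP}^1$. Since $z$ and $x\mapsto D_x$ are $J$-holomorphic, $f$ is holomorphic. So $J$ is a warped product. ∎

### Proof of the Corollary

By Schoen–Yau [SY], the manifold is conformally $\Omega/\Gamma$, where $\Gamma$ is a discrete Möbius group and $S^6\setminus\Omega$ is its limit set. The limit set has Hausdorff dimension less than $2$ ([SY, Na]; see [LM, Lemma 2.1]). It is nonempty, because $S^6$ has no Hermitian structure [L].

By Theorem B, the lifted structure is some $J_f$. By [L] it does not extend over $\infty$, so $\Gamma$ fixes $\infty$ and consists of similarities. These are not all isometries, since a compact conformal class cannot contain both a flat metric and one of positive scalar curvature.

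Choose the origin so that $\Gamma$ contains $\gamma(x)=\lambda Ax$, with $0<\lambda<1$ and $A$ orthogonal. Then $J_x=A^{-k}J_{\gamma^kx}A^k$. Letting $k\to\infty$ along a sequence with $A^k\to I$ shows that $J$ is constant.

If some $\gamma'\in\Gamma$ moved $0$, the conjugates $\gamma^k\gamma'\gamma^{-k}$, $k\geq0$, would be distinct and would have a convergent subsequence. This contradicts discreteness. So $\Gamma\subset\mathbb R_+\times U(3)$, and its limit set is $\{0,\infty\}$. ∎

## 5. The local theorem

We prove Theorem C. Assume $\phi$ is nonconstant, and extend it holomorphically to a complex neighbourhood. Put $k=\nabla\phi$ and $H=\nabla k$.

From $\langle k,k\rangle=0$ we get $Hk=0$. So the integral curves of $k$ are straight lines on which $\phi$ is constant. Differentiating $Hk=0$ gives $\nabla_kH=-H^2$, and hence
$$k(\operatorname{tr}H^l)=-l\operatorname{tr}H^{l+1}.$$
Since $\operatorname{tr}H=0$, all these traces vanish, and $H$ is nilpotent. (Compare Zhao's work on nilpotent Hessians [Z].)

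So $H$ induces a nilpotent self-adjoint operator on $k^\perp/k$. Outside a closed nowhere dense set of real points, $k\ne0$ and the Jordan type of this operator is constant on a complex neighbourhood. Fix such a point.

Choose linear coordinates $(u,v,x)\in\mathbb C\times\mathbb C\times\mathbb C^4$ centred there, with quadratic form $2uv+x\cdot x$ and with $du(k)=\phi_v\ne0$. The set $\{u=0,\ \phi=c\}$ is a graph $v=h_c(x)$. Its tangent spaces are complements to $k$ in $k^\perp$, and they project isometrically to $x$-space.

Differentiating $\phi(0,h_c(x),x)=c$ twice shows that the Hessian form of $\phi$ restricts to $-\phi_v\nabla^2h_c$ on these tangent spaces. So $B=\nabla^2h_c$ is nilpotent, with Jordan type independent of $(x,c)$.

**Claim.** *There is a holomorphic distribution $L$ on $x$-space, depending holomorphically on $c$, such that*
$$L^\perp\subset L,\qquad \langle BL,L\rangle=0,\qquad\nabla_LL\subset L .$$

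*Proof.* The tensor $T(X,Y,Z)=\langle(\nabla_ZB)X,Y\rangle$ is the third derivative of $h_c$, so it is totally symmetric.

If $B^2=0$, take $L=\ker B$. The first two conditions are clear. For sections $X,Y$ of $L$ and any $Z$,
$$\langle B\nabla_XY,Z\rangle=-T(X,Y,Z)=\langle B\nabla_ZX,Y\rangle=0 ,$$
which gives the third.

Otherwise $B$ has Jordan type $(4)$ or $(3,1)$. Let $r$ be the size of the large block. By the normal form for complex symmetric matrices, there are local holomorphic vector fields $e_0,\dots,e_{r-1}$ with
$$Be_0=0,\qquad Be_a=e_{a-1}\quad(a\geq1),\qquad\langle e_a,e_b\rangle=\delta_{a+b,r-1}.$$
If $r=3$, complete the frame by a unit vector $e_*\in\ker B$ orthogonal to the others.

Put $\omega^l_{ab}=\langle\nabla_{e_l}e_a,e_b\rangle=-\omega^l_{ba}$. The formula
$$T_{abl}=\langle\nabla_{e_l}(Be_a),e_b\rangle-\langle\nabla_{e_l}e_a,Be_b\rangle$$
gives, for every index $l$,
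$$T_{00l}=T_{01l}=T_{0*l}=T_{**l}=0,$$
$$T_{02l}=-\omega^l_{01},\qquad T_{11l}=2\omega^l_{01},\qquad T_{1*l}=\omega^l_{0*}.$$
Here the terms involving $*$ occur only when $r=3$. By symmetry of $T$,
$$\omega^l_{01}=-T_{0l2}=0\qquad(l=0,1,*).$$
For $r=4$, this proves the claim with $L=\operatorname{span}(e_0,e_1)=L^\perp$. For $r=3$ we also have
$$\omega^0_{0*}=T_{0*1}=0,\qquad \omega^*_{0*}=T_{**1}=0,\qquad\omega^1_{0*}=T_{11*}=2\omega^*_{01}=0 .$$
This proves the claim with $L=e_0^\perp=\operatorname{span}(e_0,e_1,e_*)$. ∎

The integral manifolds of $L$ are affine, and $h_c$ is affine on each of them. If $\dim L=3$, then $L$ contains exactly two isotropic 2-planes, and we choose one of them continuously. If $\dim L=4$, we choose a constant isotropic 2-plane. In every case we obtain a local foliation of $x$-space by isotropic affine 2-planes on which $h_c$ is affine, and it depends holomorphically on $c$.

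The graph of $h_c$ over one of these planes is a piece $Q$ of an isotropic affine 2-plane in $\{u=0,\ \phi=c\}$. Along $Q$, the vector $k$ is null, orthogonal to $Q$, and not tangent to $Q$. So it is tangent to exactly one of the two null planes containing $Q$, and by continuity always to the same one.

The flow lines of $k$ through $Q$ therefore sweep out an open piece of that null plane, and $\phi=c$ on it. Since $k$ is transverse to $\{u=0\}$, these pieces form a holomorphic foliation near our point. By Section 2, it defines a Hermitian structure for which $\phi$ is holomorphic. ∎

## 6. The Bernstein theorem

We prove Theorem D. The listed maps satisfy (1), because their inner functions are harmonic and have gradients spanning an isotropic subspace. Conversely, let $\phi:\mathbb R^6\to\Sigma$ be a nonconstant harmonic morphism.

**Step 1. The map $\phi$ extends to a holomorphic map $\mathbb C^6\to\Sigma$.**

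This is classical for $\Sigma=\mathbb C$, but it needs proof for $\mathbb{CP}^1$. Let $\mathcal Z$ be the complex manifold of all null planes, and let $\pi:\mathcal Z\to\mathbb R^6$ send each plane to its real point. Let $\mathcal A\subset\mathcal Z$ be the set of planes $P$ on which the local complexification of $\phi$ is constant near $\pi(P)$.

Near a given plane, write the planes as $q=w+M\zeta$ with $(w,M)$ small. Then $\mathcal A$ is defined by the holomorphic equations $\phi(w+M\zeta,\zeta)=\phi(w,0)$, for all small $\zeta$. So $\mathcal A$ is a closed analytic set, and $\phi\circ\pi$ is holomorphic on it. Put
$$\mathcal G=\{(p,\phi(\pi P)):p\in P\in\mathcal A\}\subset\mathbb C^6\times\Sigma .$$
The null planes meeting a compact set form a compact set. So $\mathcal G$ is proper over $\mathbb C^6$, and it is analytic by Remmert's proper mapping theorem.

The pull-back by $\phi\circ\pi$ of an area form on $\Sigma$ is exact, since $H^2(\mathbb R^6)=0$. By Stokes' theorem, $\phi\circ\pi$ is constant on every compact irreducible curve in $\mathcal A$. The planes of $\mathcal A$ through a given point form a projective variety, so $\phi\circ\pi$ takes only finitely many values on them. Thus $\mathcal G\to\mathbb C^6$ is finite.

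Let $x_0$ be a point given by Theorem C, and let $p$ be close to $x_0$. Some plane of $\mathcal A$ passes through $p$. Every null plane through $p$ has its real point in $\sigma(p)$, hence close to $x_0$. So, over a neighbourhood of $x_0$, the set $\mathcal G$ is exactly the graph of $\phi$.

The irreducible component of $\mathcal G$ containing this graph is a finite branched cover of $\mathbb C^6$ of degree one. It is therefore the graph of a holomorphic map. By analyticity, this map agrees with $\phi$ on $\mathbb R^6$.

**Step 2. There is a constant null vector $a\ne0$ with $\partial_a\phi=0$.**

We first show that the following condition suffices.

> $(*)$ On some nonempty open subset of $\mathbb C^6$ there is a continuous field of isotropic 2-dimensional subspaces $\Pi_x$ such that $\phi$ is constant on each $x+\Pi_x^\perp$.

If $\Pi_x\cap\Pi_y=0$, then $x+\Pi_x^\perp$ meets $y+\Pi_y^\perp$, so $\phi(x)=\phi(y)$. The condition $\Pi_x\cap\Pi_y=0$ is open and $\phi$ is nonconstant, so it never holds. Subspaces of dimension two that meet pairwise either share a line or lie in one 3-dimensional subspace. In both cases some nonzero null vector $a$ is orthogonal to all the $\Pi_x$. Then $\partial_a\phi=0$.

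Now take a chart (3) given by Theorem C, on which $d\phi\neq0$ and $N$ has constant rank. By Step 1 and the identity theorem,
$$\phi(w+m(w)\times\zeta,\ \zeta)=\phi(w,0)\qquad\text{for all }\zeta\in\mathbb C^3 .$$
These values lie in one chart of $\Sigma$. Fix $w$, and let $\rho(\zeta)$ be the row vector $\partial_q\phi$ along $P_w$. It is entire in $\zeta$. Differentiating in $w$ gives $\rho(\zeta)(I+A_\zeta)=\rho(0)\ne0$, and hence
$$j(w,\zeta)\,\rho(\zeta)=\rho(0)\operatorname{adj}(I+A_\zeta).$$
So $\rho$ is a polynomial. The right side has degree at most two, and at most one if $\operatorname{rank}N\le1$.

Suppose $j(w,\cdot)$ is nonconstant. Comparing degrees and using Lemma 1(b) shows that $\rho$ is constant. Then $\rho\cdot(Nu\times\zeta)=0$ for all $u,\zeta$, so $\operatorname{im}N=\mathbb C\rho$. If instead $j(w,\cdot)$ is constant, Lemma 1(b) applies directly. In both cases $\operatorname{rank}N\le1$.

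If $N=0$, any nonzero $a\in D$ works. Otherwise $m=m(s)$. If this curve lies in a line, Lemma 1(d) provides $a$. Assume it does not. We verify $(*)$ in two cases.

*Case $j\not\equiv1$.* Regard $s$ as a function on an open subset of $\mathbb C^6$, constant on leaves. On a smaller open set, $\rho\parallel m'(s)$ and $m'\times m''\ne0$. Since $\nabla\phi$ is tangent to the leaves, it is a multiple of $\xi(s)=(m\times m',m')$.

The vector $\xi'=(m\times m'',m'')$ is also tangent to the leaves. So $\Pi_s=\operatorname{span}(\xi,\xi')$ is isotropic of dimension two. The form $\xi^\flat=\langle\xi(s),\cdot\rangle$ is proportional to $d\phi$, so
$$0=\xi^\flat\wedge d\xi^\flat=\xi^\flat\wedge ds\wedge(\xi')^\flat .$$
Thus both $\nabla s$ and $\nabla\phi$ lie in $\Pi_s$. Each constant vector in $\Pi_{s_0}^\perp$ is therefore tangent to the level set $\{s=s_0\}$ and annihilates $\phi$ there. With the identity theorem, this gives $(*)$.

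*Case $j\equiv1$.* By Lemma 1(c) and the identity theorem, $\phi$ is constant on $P(w,m(s))$ for every $w$ in the whole plane $\Lambda_s$. By Lemma 1(d), fix $t$ and an open set of $s$ such that $\mu=m(s)-m(t)$ defines a nonconstant linear function on both $\Lambda_s$ and $\Lambda_t$.

Given $c\in\mathbb C$, choose $\tilde w\in\Lambda_t$ with $\mu\cdot\tilde w=c$. By Lemma 1(a), the plane $P(\tilde w,m(t))$ meets every $P(w,m(s))$ with $w\in\Lambda_s$ and $\mu\cdot w=c$. So $\phi$ is constant on the union of the latter planes. This union is an affine 4-plane containing a null plane. Its direction is therefore $\Pi_s^\perp$ with $\Pi_s$ isotropic, and it depends continuously on $s$. This gives $(*)$.

**Step 3. The four-dimensional case.**

We need a complexified form of Wood's theorem [Wo], and include the short proof. Let $\psi:\mathbb C^4\to\Sigma$ be a nonconstant holomorphic solution of (1). Where $k=\nabla\psi\ne0$, let $D^\pm$ be the two isotropic 2-planes containing $k$. *We claim that one of $D^\pm$ is constant.*

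As in Section 5, the Hessian induces a nilpotent self-adjoint operator on $k^\perp/k=D^+/k\oplus D^-/k$. Its image is isotropic. So on some open set the image lies in, say, $D^+/k$.

This means that, along the level sets of $\psi$, the point $[k]$ of the quadric $\mathbb{CP}^1\times\mathbb{CP}^1$ moves along the ruling $\mathbb P(D^+)$. So $D^+$ is constant along the level sets. As $D^+\subset k^\perp$, the map $\psi$ is constant on each $x+D_x^+$. Distinct planes of one family are complementary, so $D^+_x\ne D^+_y$ implies $\psi(x)=\psi(y)$. As in Step 2, $D^+$ must be constant.

**Step 4. Conclusion.**

After an isometry, $a$ is a multiple of $\partial/\partial\bar z$ on $\mathbb R^6=\mathbb C\times\mathbb R^4$. So $\phi=\phi(z,y)$ is holomorphic on $\mathbb C\times\mathbb C^4$, and it satisfies (1) in $y$ for each $z$. If $\phi$ is independent of $y$, we are done.

Otherwise, consider the planes $D^\pm$ containing $\nabla_y\phi$. They define meromorphic maps to $\mathbb{CP}^1$, holomorphic on the connected set where $\nabla_y\phi\ne0$. By Step 3, at each point one of them has zero $y$-derivative. So one of them is independent of $y$ throughout.

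Restricting this map to a generic line $y=\mathrm{const}$ gives a holomorphic map $z\mapsto D(z)$ from $\mathbb C$ to $\mathbb{CP}^1$, with $\nabla_y\phi\in D(z)$ everywhere. This says that $\phi$ is holomorphic for a warped product, which proves part 1.

For part 2, regard $\phi$ as a map on $\mathbb R^6$ independent of $x_6$. The projection $a'$ of $a$ to $\mathbb C^5$ is nonzero and annihilates $\phi$. If $a'$ is not null, then $\phi$ factors through $a'^\perp\cong\mathbb C^4$, and Step 3 provides a null vector in $\mathbb C^5$ annihilating $\phi$. So we may take $a\in\mathbb C^5$.

Then $\phi=\phi(z,y)$ with $y\in\mathbb C^3$, and $\nabla_y\phi$ lies in the null line $D(z)\cap\mathbb C^3$. These lines form a holomorphic line bundle over $\mathbb C$. Let $\eta$ be a nowhere vanishing holomorphic section. The map $\phi$ is constant on the fibres of the surjective submersion $(z,y)\mapsto(z,\langle\eta(z),y\rangle)$, so it factors through it. ∎

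## 7. Higher dimensions

Consider a holomorphic fibration of $\mathbb C^n$ by complex lines, and let $[V(q)]$ be the direction of the line through $q$. The null planes
$$(q+\mathbb CV(q))\times\{\zeta:V(q)\cdot\zeta=c\}$$
foliate $\mathbb C^{2n}$. They define a Hermitian structure $J^V$ on $\mathbb R^{2n}=\mathbb C^n$. Explicitly, $J^V=i(I-2\pi_q)$, where $\pi_q$ is the Hermitian projection onto $\mathbb CV(q)$.

Any nowhere zero holomorphic vector field $V$ with $\partial_VV=0$ gives such a fibration. In that case $V\cdot\bar q$ is $J^V$-holomorphic, and so is every holomorphic first integral of $V$.

### Proof of Theorem E(1)

By Theorem A, distinct leaves of $J$ are disjoint. So no two of the spaces $D_x\subset\mathbb C^8$ are complementary.

We use triality [C]. One family of maximal isotropic subspaces of $\mathbb C^8$ is a quadric $Q^6\subset\mathbb{CP}^7$. Two members intersect nontrivially exactly when the corresponding points are orthogonal. The maximal linear subspaces of $Q^6$ are the sets $\{D:a\in D\}$ with $a$ null, and the sets $\{D:\dim D\cap D_0=3\}$ with $D_0$ in the other family. The $D_x$ are pairwise orthogonal points of $Q^6$, so they all lie in one such set.

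In the first case, $J$ preserves the plane spanned by $\operatorname{Re}a$ and $\operatorname{Im}a$. The orthogonal $\mathbb R^6$-slices are complex submanifolds, and Theorem B applies to each of them.

In the second case, choose coordinates $(q,\zeta)$ with $D_0=\{dq=0\}$. Each leaf is then the product of a line in $q$-space, with some direction $V$, and a hyperplane $V\cdot\zeta=c$. If two leaves have non-proportional $V$, their hyperplanes meet, so their lines are disjoint. Hence $[V]$ depends only on $q$, and the lines fibre $\mathbb C^4$. So $J=J^V$. ∎

### Proof of Theorem E(2)

On $\mathbb C^4\ni(q_0,q_1,q_2,q_3)$ put
$$u=q_0-q_1q_3+q_2^2,\qquad V=(q_3-2uq_2+u^2q_1,\ 1,\ u,\ u^2).$$
This is a form of the quasi-translation without linear invariants of van den Essen and de Bondt [E, dB]. One checks that $\partial_Vu=0$, and then that $\partial_VV=0$.

The components of $V$ are linearly independent, and hence so are the products $V_i\overline{V_l}$. So the projections $\pi_q$ span the Hermitian matrices, and the differences $J^V_q-J^V_{q'}$ span $\mathfrak{su}(4)$. This algebra acts irreducibly on $\mathbb R^8$. Thus $J^V$ preserves no nonzero proper constant subspace.

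By Theorem A, the polynomial $\phi=V\cdot\bar q$ is a harmonic morphism. Suppose the constant vector $a\cdot\partial_q+b\cdot\partial_{\bar q}$ annihilates $\phi$. Then $b\cdot V+\bar q\cdot\partial_aV=0$. This gives $b=0$ and $\partial_au=0$. The partial derivatives of $u$ are linearly independent, so $a=0$. ∎

### Proof of Theorem E(3)

We use Winkelmann's free action of $\mathbb C$ on $\mathbb C^5$ [Wi]. Put
$$h=q_1q_4-q_2q_3,\qquad V=(0,0,q_1,q_2,1+h).$$
The field $V$ has no zeros and satisfies $\partial_VV=0$. It has the first integrals $q_1$, $q_2$, $h$ and
$$a=q_1q_5-(1+h)q_3,\qquad b=q_2q_5-(1+h)q_4 .$$
These map $\mathbb C^5$ to the smooth affine quadric $Y=\{q_2a-q_1b=h(1+h)\}$. The image misses the codimension-two plane $Y_0=\{q_1=q_2=0,\ h=-1\}$.

Off $Y_0$, one of $q_1,q_2,1+h$ is nonzero. Solving the resulting linear equations for $(q_3,q_4,q_5)$ shows that each fibre over $Y\setminus Y_0$ is exactly one line of $V$. The function $V\cdot\bar q$ maps each such line bijectively onto $\mathbb C$.

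So $(\mathbb R^{10},J^V)$ is biholomorphic to $(Y\setminus Y_0)\times\mathbb C$. This is not Stein, by Hartogs' theorem. ∎

### Proof of Theorem E(4)

On $\mathbb R^{14}=\mathbb C^4\times\mathbb C^3\ni(q,p)$, let $A$ be the skew $4\times4$ matrix with
$$(A_{12},A_{13},A_{14})=(p_1,p_2,p_3),\qquad(A_{34},A_{42},A_{23})=(\bar p_1,\bar p_2,\bar p_3).$$
Then $\langle\nabla A_{ij},\nabla A_{kl}\rangle=2\varepsilon_{ijkl}$. Put
$$g_i=\bar q_i+\sum_jA_{ij}q_j,\qquad \phi=g_1g_2g_3g_4 .$$
Each $g_i$ is harmonic, and
$$X_i:=\nabla g_i=2\partial_{q_i}+2\sum_jA_{ij}\partial_{\bar q_j}+\sum_jq_j\nabla A_{ij}.$$
Hence
$$\langle X_i,X_k\rangle=2A_{ki}+2A_{ik}+2\sum_{j,l}\varepsilon_{ijkl}q_jq_l=0 ,$$
and so $\phi$ is a harmonic morphism.

Modulo the vectors $\partial_{\bar q_j}$ we have $[X_i,X_k]=-4\nabla A_{ik}$. Those vectors are orthogonal to one another and to every $\nabla A_{ik}$, and they are null. Therefore
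$$\langle[X_1,X_2],[X_3,X_4]\rangle=32. \tag{5}$$

Suppose $\phi$ is holomorphic for a Hermitian structure on some open set, possibly after adding variables. Shrink the set so that $\phi\neq0$ on it. Then the polynomial $\phi$ is a nonzero constant on each whole leaf. So each factor $g_i$ is a polynomial without zeros on the leaf, and is therefore constant there.

It follows that the $X_i$ are sections of $D^\perp=D=T^{0,1}$. By integrability, so are their brackets. Since $D$ is isotropic, this contradicts (5). ∎
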